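\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathsf c}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Activated dynamics for the random-bond Ising model\\ in the phase coexistence region}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Glauber dynamics of the ferromagnetic Ising model on $\Z^2$ with weak independent bond disorder, at a fixed low temperature. Huse and Henley predicted in 1985 that interfaces are pinned by barriers which grow as a power of their length, so that domains evolve on logarithmic time scales. We prove this. In a box of side $N$ with plus boundary condition, the minus droplet hardly moves before time $\exp(N^c)$, and the relaxation and mixing times are at least $\exp(N^c)$. No regularity of the Wulff crystal is assumed. The main static step shows that the free energy of an interface has polynomial deviations in every direction.
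\end{abstract}

\tableofcontents

\section{Introduction and definitions}

\subsection{Introduction}

In the pure Ising model at low temperature, a droplet shrinks under the effect of its curvature. In the plane, the upper bound on the mixing time with plus boundary condition was lowered from $\exp(N^{1/2+o(1)})$ to a quasi-polynomial in \cite{Mar94,MT10,LMST}, and very recently to a polynomial by Ganguly and Gheissari \cite{GG26}.

Huse and Henley \cite{HH85} argued that any amount of bond disorder changes this picture. Interfaces should be pinned by typical fluctuations of the couplings, with barriers growing as a power of the length. In time $t$, only droplets of size polylogarithmic in $t$ should disappear. The rigorous results known to us rest on another mechanism, that of rare regions \cite{HF87,Mar99}. In the phase coexistence region, Wouts \cite{Wou} proved in this way that the averaged autocorrelation decays no faster than a power of time, and that the relaxation time in a box with plus boundary condition is at least $N^\kappa$. The rare regions of a box of side $N$ only create barriers of order $\log N$, so this method stops at polynomial times.

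Our main result (Theorem \ref{thm:main}) replaces $N^\kappa$ with $\exp(N^c)$ on the square lattice. It follows that the quenched autocorrelation decays more slowly than any stretched exponential (Theorem \ref{thm:auto}), unlike that of the pure model \cite{GG26}.

The obstacle specific to a lattice is that the quenched surface tension might have flat pieces or cusps. A single direction in which interfaces move freely would suffice to erase a droplet, so all directions must be treated. In first passage percolation, the method of Newman and Piza \cite{NP95} gives polynomial fluctuations in directions of curvature, and only logarithmic ones otherwise. The regularity of limit shapes has seen recent progress for that model \cite{OAI26}, which we do not use. We prove directly that Ising interfaces have polynomial deviations in every direction (Theorem \ref{thm:dev}).

Our exponent $c$ is far from the predicted value. We also need weak, smooth disorder and a low temperature. Bernoulli dilution, temperatures near the critical point and dimensions $d\geqslant3$ are not covered.

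The rest of this section contains the definitions. The results are stated in Section \ref{sec:results}. Heuristics and proofs are in Section \ref{sec:proofs}.

\subsection{The random-bond Ising model}

Let $(g_e)$ be independent standard Gaussian variables indexed by the edges of $\Z^2$, with law $\P$. The couplings are $J_e=\phi(g_e)$, where
\[
\phi:\mathbb R\to[9/10,1]\ \text{ is of class }\mathcal C^2,\qquad \phi'>0,\qquad \phi'\text{ and }\phi''\text{ are bounded}.
\]
For instance, $J_e$ may be uniform on an arbitrarily short subinterval of $[9/10,1]$. The Ising measure $\mu^{J,+}_{N}$ on $\Lambda_N=\{1,\dots,N\}^2$, with plus spins outside, gives to $\sigma$ a weight proportional to $\exp(\frac\beta2\sum_{e=\{x,y\}}J_e\sigma_x\sigma_y)$. An edge with opposite spins thus has relative weight $t_e=e^{-\beta J_e}$. We write $\mu^{J,+}$ for the infinite volume plus phase.

The letters $c,C$ denote positive constants that depend only on $\phi$, and $\beta$ is always large. The Euclidean norm is $|\cdot|$.

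\subsection{Interfaces and surface tension}

We identify each edge with its dual edge. For a set $\eta$ of dual edges, let $t^\eta=\prod_{e\in\eta}t_e$ and let $\partial\eta$ be its set of vertices of odd degree. For a finite set $D$ of dual edges, put
\[
Z(D)=\sum_{\eta\subset D,\ \partial\eta=\emptyset}t^\eta,\qquad
G_D(x,y)=\frac1{Z(D)}\sum_{\eta\subset D,\ \partial\eta=\{x,y\}}t^\eta,\qquad T_D=-\log G_D .
\]
So $G_D$ is the two-point function of the dual Ising model, and $T_D(x,y)$ is the free energy of an interface from $x$ to $y$ in $D$. By the Griffiths inequalities, $T_D$ satisfies the triangle inequality, decreases with $D$ and increases with $g$. Infinite domains are obtained as monotone limits, and $T$ refers to the whole plane. We set $\bar T(y-x)=\E T(x,y)$. The quenched surface tension is the norm $\tau(z)=\lim_k\bar T(kz)/k\leqslant\bar T(z)$. A linear form $x\mapsto\xi\cdot x$ is \emph{supporting} if it is at most $\tau$, with equality in some direction.

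\subsection{The Glauber dynamics}

As in \cite{Wou}, the flip rates are of finite range, translation invariant, attractive, bounded above and below, and satisfy detailed balance. The heat bath dynamics is an example. We write $\mathcal T_{\rm rel}^N$ and $\mathcal T_{\rm mix}^N$ for the inverse spectral gap and the total variation mixing time in $\Lambda_N$ with plus boundary condition. The infinite volume semigroup is $P^J_t$. Finally, $\mathcal C(\sigma)$ is the set of sites joined to $\Lambda_N^c$ by a nearest neighbor path of plus spins, $\Lambda_N^c$ included.

\section{Main results}\label{sec:results}

\subsection{Activated dynamics in finite volume}

\begin{theorem}\label{thm:main}
There are $c>0$ and $\beta_0<\infty$ such that, for $\beta\geqslant\beta_0$ and $N$ large enough, the following holds with $\P$-probability at least $1-N^{-c}$.
\begin{enumerate}[i.]
\item Both $\mathcal T^N_{\rm rel}$ and $\mathcal T^N_{\rm mix}$ are at least $\exp(N^c)$.
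\item Start the dynamics with all spins of $\Lambda_N$ equal to $-1$. With probability at least $1-\exp(-N^c)$, we have $|\mathcal C(\sigma(t))\cap\Lambda_N|\leqslant N^{2-c}$ for all $t\leqslant\exp(N^c)$.
\end{enumerate}
\end{theorem}

In other words, a square droplet of side $(\log t)^{1/c}$ is almost intact at time $t$. The general upper bound $\exp(C\beta N)$ \cite{Mar99} shows that $\log\log\mathcal T_{\rm mix}^N$ is of order $\log N$.

\subsection{Slow dynamics in infinite volume}

\begin{theorem}\label{thm:auto}
For $\beta\geqslant\beta_0$ and $t$ large enough, with $\P$-probability at least $1-(\log t)^{-c}$,
\[
\operatorname{Var}_{\mu^{J,+}}(P_t^J\sigma_0)\geqslant\exp\big(-(\log t)^C\big).
\]
\end{theorem}

\subsection{Deviations of the interface free energy}

\begin{theorem}\label{thm:dev}
There are $c_0\in(0,1)$ and $C<\infty$ such that, for $\beta\geqslant\beta_0$ and all $x,y$ with $|x-y|$ large enough,
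\[
\P\big(T(x,y)\leqslant\bar T(y-x)-|x-y|^{c_0}\big)\geqslant|x-y|^{-C}.
\]
\end{theorem}

\section{Proofs}\label{sec:proofs}

\subsection{Heuristics and organization of the proofs}

A droplet of side $N$ stores a surface energy of order $N$, and must sweep an area $N^2$ to disappear. Suppose that it never meets a barrier $B$. Each time the interface approaches unexplored couplings, Theorem \ref{thm:dev} gives it a chance, polynomial in $1/B$, of finding a much better position and losing energy. When $N$ is a large power of $B$, these losses exceed the available energy. Hence the droplet gets stuck. This is done in Section \ref{sec:erosion}, and Section \ref{sec:bottleneck} turns the stuck droplet into a bottleneck.

Theorem \ref{thm:dev} follows from a change of measure when the interface stays in a thin tube. The difficulty is a whole cone of directions in which interfaces cost almost nothing beyond a linear form. We rule this out in Section \ref{sec:frames}, by descending through the scales. Suppose that there are cheap roads in two directions. If a road wiggles, some of its pieces point out of the cone, and we widen the cone. If both roads are straight, we build a grid of much thinner roads with a much smaller cost per road. The cone cannot widen forever, so the costs eventually fall below the fluctuations due to the noise, which is impossible. Theorem \ref{thm:dev} is deduced in Section \ref{sec:dev}.

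Sections \ref{sec:lines} to \ref{sec:tension} collect the tools, which are variants of known ones.

\subsection{Random lines}\label{sec:lines}

We use the random line representation \cite{PV99}. A fixed rounding rule at the vertices of degree four splits any $\eta$ into lines. An \emph{arc} is a connected portion of a line. Exploring an arc $\gamma$ reveals a set $\Delta(\gamma)\supset\gamma$ of edges incident to it, and
\[
G_D(x,y)=\sum_{\gamma:x\to y}q_D(\gamma),\qquad q_D(\gamma)=t^\gamma\,\frac{Z(D\setminus\Delta(\gamma))}{Z(D)}\leqslant t^\gamma .
\]
The weight $q_D(\gamma)$ increases when edges outside $\gamma$ are removed from $D$. Summing over one arc at a time gives, for edge-disjoint arcs $\gamma_i\subset U_i$ from $x_i$ to $y_i$,
\begin{equation}\label{eq:arcs}
\sum_{\gamma_1,\dots,\gamma_k}t^{\cup\gamma_i}\,\frac{Z(D\setminus\cup\Delta(\gamma_i))}{Z(D)}\leqslant C^k\prod_{i=1}^kG_{U_i\cap D}(x_i,y_i).
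\end{equation}
The constant accounts for the choice of the first and last edges of an arc.

Call $f$ \emph{$\kappa$-semiconcave} if $f(g)-\kappa|g|^2/2$ is concave.

\begin{lemma}\label{lem:basic}
Let $\square$ be the square of center $x$ and side $20|x-y|$.
\begin{enumerate}[i.]
\item $0.85\,\beta\|x-y\|_1\leqslant T_D(x,y)\leqslant\beta\operatorname{dist}_D(x,y)$, and $T(x,y)\leqslant T_\square(x,y)\leqslant T(x,y)+1$.
\item $T_D(x,y)$ is $C\beta$-semiconcave in $g$, and $T_\square(x,y)$ is $C\beta|x-y|^{1/2}$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound comes from restricting $D$ to one path. The other bounds in (i) are Peierls estimates. The cluster expansion \cite{KP86} gives
\begin{equation}\label{eq:cluster}
\log q_D(\gamma)=-\beta\sum_{e\in\gamma}\phi(g_e)-\sum_{A\subset D,\ A\cap\Delta(\gamma)\neq\emptyset}\Psi(A),
\end{equation}
where $A$ is connected, $\Psi(A)$ depends only on $g|_A$, and $\Psi(A)$ and its first two derivatives are bounded by $e^{-c\beta|A|}$. The Hessian of \eqref{eq:cluster} therefore has norm at most $C\beta$, and its gradient has norm at most $C\beta|\gamma|^{1/2}$. A sum of log-convex functions is log-convex, and the mean length of $\gamma$ in $\square$ is at most $C|x-y|$. This proves (ii).
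\end{proof}

We need paths that play the part of geodesics. A set of edges is \emph{admissible} if it is cut out by a Boolean combination of at most $20$ half-planes. Given $\Lambda>0$, a path $\pi$ from $x$ to $y$ in $D$ is \emph{taut} if, for every $k\geqslant1$, all successive subpaths $\pi_i$ from $x_i$ to $y_i$, and all admissible $U_i\supset\pi_i$,
\begin{equation}\label{eq:taut}
\sum_{i=1}^kT_{U_i\cap D}(x_i,y_i)+\sum_{i=0}^kT_D(y_i,x_{i+1})\leqslant T_D(x,y)+k\Lambda,\qquad y_0=x,\ x_{k+1}=y.
\end{equation}
If $D$ has diameter $r$ and $\Lambda\geqslant C\log r$, a taut path exists. Indeed there are at most $r^{Ck}$ choices of points and domains, so by \eqref{eq:arcs} the lines that violate \eqref{eq:taut} weigh less than $G_D(x,y)$. By the triangle inequality, a subpath of a taut path satisfies \eqref{eq:taut} with $(k+2)\Lambda$ in place of $k\Lambda$.

\subsection{Two Gaussian estimates}

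The first estimate says that the distribution of a semiconcave function has no sharp lower edge. For concave functions it follows from Ehrhard's inequality, as in \cite{PaV18}; see also \cite{Chen}.

\begin{lemma}\label{lem:amp}
There is an absolute constant $C_0\geqslant1$ with the following property. Let $f$ be a $\kappa$-semiconcave function of a standard Gaussian vector, let $p\leqslant1/2$ and $b>0$. If $\P(f\leqslant s)\geqslant p$ and $\P(f\leqslant s-b)<p^{C_0}$, then
\[
\E f\leqslant s+C_0\big(b+\kappa\log(1/p)\big).
\]
\end{lemma}

\begin{proof}
Suppose that $\P(f\geqslant s+h)\geqslant p^j$ with $j\geqslant1$. We use the F\"ollmer drift \cite{Leh13}. On a Brownian motion $W$ there are adapted drifts $u,u'$ such that $X=W_1+\int_0^1u$ and $X'=W_1+\int_0^1u'$ are Gaussian vectors conditioned on $\{f\leqslant s\}$ and on $\{f\geqslant s+h\}$, with
\[
\E\int|u|^2\leqslant2\log(1/p),\qquad\E\int|u'|^2\leqslant2j\log(1/p).
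\]
Put $m=j^{-1/2}$ and $Y=X+m(X-X')$. The drift of $Y$ is $(1+m)u-mu'$, so the law of $Y$ has relative entropy at most $C\log(1/p)$. Semiconcavity gives $f(Y)\leqslant s-mh+\kappa m|X-X'|^2$. With probability at least $1/2$ we have $|X-X'|^2\leqslant Cj\log(1/p)$. The entropy inequality then yields
\[
\P\big(f\leqslant s-m(h-C\kappa j\log(1/p))\big)\geqslant p^{C_0}.
\]
Hence $h<b\sqrt j+C\kappa j\log(1/p)$. Integrating this tail bound proves the lemma.
\end{proof}

The second estimate is the classical change of measure of \cite{WA90,NP95}.

\begin{lemma}\label{lem:shift}
Let $Z=\min_{(x,y)}[\psi_{x,y}+T_U(x,y)]$, where the $\psi_{x,y}$ increase with $g$, all pairs satisfy $|x-y|\geqslant n$, and $|U|\leqslant n^3$. For $n\geqslant C$ and every $s$,
\[
\P\big(Z\leqslant s-c\beta n|U|^{-1/2}\big)\geqslant\tfrac1{10}\P(Z\leqslant s)^2-e^{-n/2}.
\]
The same holds conditionally on any couplings outside $U$.
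\end{lemma}

\begin{proof}
By a Peierls estimate, outside an event of probability $e^{-n/2}$, half of the edges of every line of length at least $n$ in $U$ satisfy $|g_e|\leqslant C$. In that case, by \eqref{eq:cluster}, subtracting $|U|^{-1/2}$ from each $g_e$, $e\in U$, lowers $Z$ by at least $c\beta n|U|^{-1/2}$. This translation has norm one. By Cauchy--Schwarz it maps any event $A$ to one of probability at least $\P(A)^2/e$.
\end{proof}

\subsection{Surface tension and reduced costs}\label{sec:tension}

The next bound is obtained by Alexander's method \cite{Ale97}.

\begin{lemma}\label{lem:alex}
For $|z|$ large, $\bar T(z)\leqslant\tau(z)+C\beta|z|^{3/4}$.
\end{lemma}

\begin{proof}
Take $\xi$ supporting at $z$, put $a(v)=\bar T(v)-\xi\cdot v\geqslant0$ and $n=|z|^{3/4}$. The skeleton of a line from $0$ to $kz$ is defined by $x_0=0$, with $x_{i+1}$ the vertex after the last visit to the ball of radius $n$ around $x_i$. Its points are $n$-separated and its steps have length at most $n+1$. There are at most $(Cn)^m$ skeletons with $m$ steps. For each of them, $\sum_iT_\square(x_i,x_{i+1})$ is $C\beta\sqrt{mn}$-Lipschitz. By Gaussian concentration, with probability tending to one as $k\to\infty$, all these sums exceed their mean minus $mn^{2/3}$.

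By \eqref{eq:arcs}, some skeleton has $\sum_iT(x_i,x_{i+1})\leqslant T(0,kz)+Cm\log n$. It satisfies $m\leqslant Ck|z|/n$ and $\sum_ia(x_{i+1}-x_i)\leqslant2mn^{2/3}+o(k)$. Letting $k\to\infty$ we get $z=\sum_v\alpha_vv$, with $\alpha_v\geqslant0$, $|v|\leqslant n+1$ and $\sum_v\alpha_va(v)\leqslant C|z|n^{-1/3}$. By linear programming, two vectors $v$ suffice. Rounding their coefficients and using subadditivity gives $a(z)\leqslant C|z|n^{-1/3}+C\beta n$.
\end{proof}

We also use a stationary potential, in the spirit of the Busemann functions of \cite{DH14}.

\begin{lemma}
Let $\xi$ be supporting. On an enlarged space there is a function $\Phi$, whose increments are jointly stationary with $g$, such that
\[
\Phi(y)-\Phi(x)\leqslant T(x,y),\qquad\E[\Phi(y)-\Phi(x)]=\xi\cdot(y-x).
\]
\end{lemma}

\begin{proof}
Let $\Phi_n(x)$ be the minimum of $\xi\cdot y+T(y,x)$ over $y$ in the boundary of a box of side $n$. It satisfies the inequality. By concentration, and since $\xi$ is supporting, $\E\Phi_n(x)=\xi\cdot x+o(n)$ uniformly in the box. Translate $(g,\nabla\Phi_n)$ by a uniform point of the box and take a weak limit.
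\end{proof}

The reduced free energy $\tilde T_U(x,y)=T_U(x,y)-\Phi(y)+\Phi(x)$ is nonnegative. For an oriented path $\pi$ we set
\[
\cost(\pi)=\sup\sum_i\big[\tilde T_{U_i}(x_i,y_i)-\Lambda\big]\geqslant0,
\]
where the supremum runs over the families that appear in \eqref{eq:taut}, the empty one included. We will use the following immediate properties.
\begin{itemize}
\item The costs of successive subpaths of $\pi$ add up to at most $\cost(\pi)$.
\item The cost of a concatenation is at most the sum of the costs, plus $\Lambda$ per junction.
\item If $\pi$ goes from $x$ to $y$ in an admissible $U$, then $\tilde T_U(x,y)\leqslant\cost(\pi)+\Lambda$.
\item A subpath from $x$ to $y$ of a taut path in $D$ has cost at most $\tilde T_D(x,y)+2\Lambda$.
\end{itemize}

\subsection{Absence of cheap frames}\label{sec:frames}

\subsubsection{Roads and frames}

Fix a supporting $\xi$. We use orthonormal coordinates $(s,y)$ with $s(x)=\xi\cdot x/|\xi|$, and call $s$ the \emph{time}. The \emph{height} for the slope $\theta$ is $h_\theta=y-\theta s$. Since $|\xi|\leqslant\sqrt2\beta$, Lemma \ref{lem:basic} gives
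\begin{equation}\label{eq:cone}
|v|\leqslant2s(v)_++\tfrac2\beta\big(\tau(v)-\xi\cdot v\big).
\end{equation}
A \emph{crossing} of an interval $I$ is a path that stays in $\{s\in I\}$ and goes from one side of this slab to the other. A path \emph{passes the gate} $(t,A)$ if all its points with $|s-t|\leqslant5$ have their height in the interval $A$. All translations are rounded to lattice vectors, which our margins allow.

We take $L=K^{C_1}$ and $M=C_2KL\log L$. The constants $C_1$, $C_2$, $K$ and $\beta$ are chosen large, in this order. The constants $C$ below do not depend on them.

\begin{definition}
Let $-3\leqslant\theta_-<\theta_+\leqslant3$ and $n>0$. Put $\Theta=\theta_+-\theta_-$, $w=\Theta n/L$ and $\Lambda=C(\beta+\log w)$. A \emph{road} of slope $\theta$ and cost $\cc$ is a random path $\pi$ such that:
\begin{enumerate}[(a)]
\item $\pi$ is a crossing of $[-n,2n]$ contained in $\{|h_\theta|\leqslant w\}$;
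\item $\pi$ passes the gates $(0,A)$ and $(n,A)$, with $A=[-w/K^2,w/K^2]$;
\item $\pi$ is a function of the couplings in $\{|s|\leqslant10n,\ |h_\theta|\leqslant100Kw\}$ and of auxiliary variables independent of $(g,\Phi)$;
\item $\E\cost(\pi)\leqslant\cc$.
\end{enumerate}
A \emph{frame} is a pair of roads with slopes $\theta_\pm$. It is \emph{cheap} if $w\geqslant K^{10}$ and both roads have cost $\cc=w^{1/100}\Theta^M$.
\end{definition}

\begin{proposition}\label{prop:frame}
There is no cheap frame.
\end{proposition}

From now until the end of its proof, we are given a cheap frame. We argue for the road of slope $\theta_+$, the other being symmetric, and write $h=h_{\theta_+}$. In the coordinates $X=h_{\theta_-}/w$ and $Y=-h_{\theta_+}/w$, the first road runs horizontally and the second one vertically, both in the increasing direction. They have half-width $1$ and length $3L$. A unit of $X$ or $Y$ takes a time $n/L$, which we call a \emph{cell}.

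Costs of successive subpaths add up to at most the total. So some crossing of $k\leqslant2.5L$ cells by a road has mean cost at most $Ck\cc/L$. By stationarity, we may translate it anywhere. We call such paths \emph{pieces}. Two pieces that traverse each other's band meet, and we can pass from one to the other.

\subsubsection{Parallel copies}

Let $I\subset[-n/2,3n/2]$ be an interval with $|I|\geqslant n/K$, and let $m\geqslant1$. We write $V_i$ for the translate of a set $V$ by $(X,Y)=(100i,100i)$. Put
\[
\M=\{s\in I,\ |Y|\leqslant10\},\qquad O=\Big(\bigcup_{i=1}^m\M_i\Big)^c,\qquad O^i=O\cup\M_i .
\]
We build an \emph{entry staircase} in $O$. For $-2K\leqslant i\leqslant m$, it has a vertical piece that covers $|Y-100i|\leqslant60$, thirty units to the left of $\M_i$. A horizontal piece at $Y=100i+50$ leads from each vertical piece to the next. The \emph{exit staircase} is built in the same way thirty units to the right, for $0\leqslant i\leqslant m+2K$. Counting $\Lambda$ per piece, their mean total cost is at most
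\[
\cc_*=C(m+K)(\cc/L+\Lambda).
\]
Let $u$ be the first point of the entry staircase and $v$ the last point of the exit staircase. Let $\omega$ consist of the couplings in $O$ and the auxiliary variables of the two extreme pieces. By (c), $u$ and $v$ are functions of $\omega$, while the couplings in the $\M_i$ are independent of $\omega$.

A \emph{shape} is a parallelogram in $\{s\in I,\ |h|\leqslant2w\}$ which joins the two sides of the slab and has vertical width at least $w/K$. We may remove from it the two walls that force a path to pass two given gates, of width at least $100$. For a shape $U$ we define
\[
Z_{i,U}=\min_{x,y}\big[T_{O^i}(u,x)+T_{U_i}(x,y)+T_{O^i}(y,v)\big],\qquad Z_0=T_O(u,v),\qquad\delta\Phi=\Phi(v)-\Phi(u),
\]
where $x$ and $y$ range over the two ends of $U_i$. All these free energies are at least $\delta\Phi$. Given $\omega$, the variable $Z_0$ is constant, and $Z_{i,U}$ is a $C\beta$-semiconcave function of the couplings in $\M_i$. Going through a horizontal piece at $Y=0$ shows that
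\begin{equation}\label{eq:ref}
\E(Z_0-\delta\Phi)\leqslant C\big(\cc|I|/n+\cc_*\big).
\end{equation}

\begin{lemma}\label{lem:floor}
We have $\beta\leqslant\Lambda\leqslant C\cc/\sqrt L$. In particular $\Theta\geqslant w^{-1/100}$, and $w\to\infty$ as $\beta\to\infty$.
\end{lemma}

\begin{proof}
Take $m=1$, $I=[0,n]$ and $U=\{s\in I,\ |h|\leqslant w\}$. Going through a copy of the road bounds $\E(Z_{1,U}-\delta\Phi)$ as in \eqref{eq:ref}. So $\E|Z_{1,U}-Z_0|\leqslant C(\cc+K\Lambda)$. Lemma \ref{lem:shift}, applied given $\omega$ at a median of $Z_{1,U}$, bounds this mean from below by $c\beta\sqrt{n/w}=c\beta\sqrt{L/\Theta}$.

If $\log w\leqslant\beta\Theta^{-1/2}$, the last quantity is at least $c\sqrt L\Lambda$, and the claim follows. Otherwise $w\geqslant e^{\beta/3}$ and $\cc\geqslant w^{1/100}(\log w)^{-2M}\geqslant L\Lambda$ for large $\beta$.
\end{proof}

The next lemma says that whatever a road does with a small probability can be done surely, at a controlled cost. It is here that we use Lemma \ref{lem:amp}.

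\begin{lemma}\label{lem:narrow}
Let $\mathcal S$ be a finite family of shapes. Let $I^+$ be $I$ extended by $50$ cells on each side. Assume that, with probability at least $q$, the road contains a crossing of $I^+$ of cost at most $\cc_1$, which itself contains a crossing of $I$ lying in a shape of $\mathcal S$. Put $p=q/(4|\mathcal S|)$.

Then there are $U\in\mathcal S$ and a random crossing of the middle three quarters of $I$ with the following properties. It lies in $U$, it never goes back in time by more than $Cw$, and it depends only on the couplings in $\M$ and on auxiliary variables. Its mean cost, even with $\Lambda/2$ in place of $\Lambda$, is at most
\begin{equation}\label{eq:narrow}
C\Big(\cc_1+\frac{\cc|I|}{qn}+Kp^{-C}\frac{\cc}{\sqrt L}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take $m=\lceil32q^{-1}p^{-C_0}\rceil$ and $b=C[\cc_1+q^{-1}(\cc|I|/n+\cc_*)]$, with $C$ large.

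\emph{Step 1: a good copy.} Go through the staircases and the $i$-th translate of the road. Since $\delta\Phi\leqslant Z_0$, Markov's inequality gives $\P(\min_UZ_{i,U}\leqslant Z_0+b)\geqslant q/2$. Call $i$ \emph{useful} if $\P(Z_{i,U}\leqslant Z_0+b\mid\omega)\geqslant p$ for some $U$. Each $i$ is useful with probability at least $q/4$. So with probability at least $q/8$ there are at least $qm/8$ useful indices. By \eqref{eq:ref}, with probability at least $q/16$ we have in addition
\begin{equation}\label{eq:ref2}
\E(Z_0-\delta\Phi\mid\omega)\leqslant b/4 .
\end{equation}
Call $i$ a \emph{trap} if $\P(Z_{i,U}\leqslant Z_0-b\mid\omega)\geqslant p^{C_0}$ for some $U$. Suppose that there are at least $2p^{-C_0}$ traps. By conditional independence, we then have $\delta\Phi\leqslant Z_0-b$ with conditional probability at least $1/2$. This contradicts \eqref{eq:ref2}. Thus some useful index is not a trap, and Lemma \ref{lem:amp} applies to it.

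By the pigeonhole principle, there are a fixed $i$, a fixed $U$, and an $\omega$-measurable event $\mathcal E$ with $\P(\mathcal E)\geqslant p^C$, such that
\[
\E(Z_{i,U}-\delta\Phi\mid\mathcal E)\leqslant C\big(b+\beta\log(1/p)\big).
\]
Let $\pi^*$ be a taut path in $U_i$, with parameter $\Lambda/2$, between the points that achieve the minimum in $Z_{i,U}$. Its mean cost given $\mathcal E$ obeys the same bound, up to $C\Lambda$. Two points of a shape with the same time are at distance at most $Cw$ in it. So, by tautness, $\pi^*$ never goes back by more than $Cw$.

\emph{Step 2: removing the conditioning.} The event $\mathcal E$ is independent of the couplings in $\M_i$. Using new auxiliary variables, we can therefore sample a second system $(g',\Phi')$, with the law conditioned on $\mathcal E$, such that $g'=g$ in $\M_i$. Let $\pi^*$ be the path of Step 1 in this second system. We must bound its cost for $\Phi$.

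Put $\chi=\Phi-\Phi'$. Along a path in $\M_i$, the function $\chi$ decreases by at most the $\Phi$-cost plus $\Lambda$. It increases by at most the $\Phi'$-cost plus $\Lambda$. We use three pieces in $\M_i$:
\begin{itemize}
\item a vertical piece $V'$ of the second system, at time $|I|/16$ from the left end, whose mean $\Phi'$-cost is at most $Cp^{-C}\cc/L$;
\item a horizontal piece $H$ of the first system, at $Y=100i-5$;
\item a vertical piece $V$ of the first system, at time $|I|/16$ from the right end.
\end{itemize}
Let $a$ and $a'$ be the last points of $V'$ and $V$ on $\pi^*$. Go from $a$ backward along $V'$, then forward along $H$, then forward along $V$ to $a'$. This shows that $\chi(a)-\chi(a')$ is at most the sum of the three costs, plus $3\Lambda$. Now
\[
\tilde T_{U_i}(a,a')=\big[T_{U_i}(a,a')-\Phi'(a')+\Phi'(a)\big]+\chi(a)-\chi(a').
\]
By tautness and Lemma \ref{lem:floor}, the part of $\pi^*$ from $a$ to $a'$ has mean cost at most \eqref{eq:narrow}. It contains the crossing of the middle three quarters of $I$ by $\pi^*$. We translate that crossing back to $\M$.
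\end{proof}

\subsubsection{Roads are directed and can be chained}

Let $\bar\pi$ be a crossing of $[-3n/4,7n/4]$ contained in the road.

\begin{lemma}\label{lem:directed}
With probability at least $9/10$, any two points $x,y$ of $\bar\pi$, in this order, satisfy $|y-x|\leqslant2s(y-x)_++w^{0.8}$. In particular $|\theta_\pm|\leqslant2.1$.
\end{lemma}

\begin{proof}
Concatenate $k$ translates of each road, alternately, with the junctions outside $\bar\pi$ and its analogue. Put $\psi(x)=\Phi(x)-\xi\cdot x$. Consider one leg, from $a$ to $a'$, and cut it at $x$ and $y$. We get
\[
\tau(y-x)-\xi\cdot(y-x)\leqslant\cost+3\Lambda+3\mathcal D+\psi(a')-\psi(a),
\]
where $\mathcal D$ is the maximum of $(\tau-T)_+$ over pairs of points in the band. By concentration, $\E\mathcal D\leqslant C\beta\sqrt{n\log n}$.

The increments of $\psi$ telescope over the legs. Their sum has mean $O(\beta n)$, uniformly in $k$, because the two extreme points are within $Cn$ of deterministic ones. Let $k\to\infty$. By Lemma \ref{lem:floor}, the maximum of the left side over $x,y$ has mean at most $w^{0.7}$. We conclude with Markov's inequality and \eqref{eq:cone}.
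\end{proof}

From now on, $\eps=\Theta/(KL)$ and $\lambda=n/K$. Note that $\eps\lambda=w/K^2$.

\begin{lemma}\label{lem:chain}
Let $P$ be a path given by Lemma \ref{lem:narrow} for $I=[-n/2,3n/2]$, with mean cost $\cc_2$. Assume that it passes gates $(t,A)$ and $(t+\Delta,A')$, with $0\leqslant t<t+\Delta\leqslant n$. Let $\theta'\geqslant\theta_+-\eps$ satisfy
\[
(\theta'-\theta_+)\Delta\leqslant\min A'-\max A-20 .
\]
Then there is a road of slope $\theta'$ and cost $(Ln/\Delta)^C(\cc+\cc_2)$, for any frame with parameters $n'=L^2n$ and $\Theta'\geqslant\max(\Theta,|\theta'-\theta_-|)/2$.
\end{lemma}

\begin{proof}
Let $P_j$ be the translate of $P$ by $j(\Delta,\theta'\Delta)$ in the coordinates $(s,y)$, and put $t_j=t+j\Delta$. At time $t_{j+1}$, the first gate of $P_{j+1}$ is lower than the second gate of $P_j$. Every $n/100$ units of time, we also place a \emph{connector}. This is a piece of the other road, $C$ cells long, that descends across the tube $\{|h_{\theta'}|\leqslant C'w\}$. Here $C'$ and then $C$ are large.

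We say that $P_j$ is \emph{current} from the first time we reach $t_j$ until the first time we reach $t_{j+1}$. We start on a current copy and always move forward along the path we are on. We switch to the current copy whenever we meet it, and to a connector when we meet it for the first time.

We are never strictly below the current copy. Indeed, this cannot begin without our meeting that copy, which extends $n/4$ beyond its gates, while we go back by at most $C$ cells. When the index changes, the property is kept thanks to the order of the gates. Earlier copies do not rise more than $Cw$ above the line of slope $\theta'$. So, outside the connectors, we stay in the tube, and we meet every connector. Each connector ends below the tube, so it leads us back to a current copy. Therefore we never reach the end of a copy.

Covering $[-n',2n']$ takes at most $(Ln/\Delta)^C$ switches, which gives the cost. All the paths used, and the couplings on which they depend, have $|h_{\theta'}|\leqslant C\Theta'n+CKw$. This is less than $w'/K^2$, where $w'=L\Theta'n$. So (a), (b) and (c) hold.
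\end{proof}

\subsubsection{Proof of Proposition \ref{prop:frame}}

We construct another cheap frame for which $\log n-M\log\Theta$ is smaller by at least $1$. This quantity is bounded below, so iteration gives a contradiction.

Call the road \emph{regular} if its cost is at most $10\cc$ and the event of Lemma \ref{lem:directed} holds. This has probability at least $4/5$. Let $h(t)$ be the height of $\bar\pi$ when it first reaches time $t$. On a regular road, all points with $|s-t|\leqslant5$ have height $h(t)+O(w^{0.8})$. For $i\geqslant0$ with $\Delta=2^{-i}\lambda\geqslant w^{0.9}$, a \emph{rise of level $i$} is an interval $[t,t+\Delta]\subset[0,n]$, with $t\in\Delta\Z$, such that
\[
h(t+\Delta)-h(t)>2^{-i/2}\eps\lambda .
\]
The right side is at least $w^{0.93}$. For the other road, we reverse the sign of the heights.

\emph{Case 1: one of the roads, say the first, is regular and has a rise with probability at least $1/4$.} For some level $i$ this probability is at least $q=2^{-i}/8$. Place gates of width $2^{-i/2}\eps\lambda/10$, taken from a fixed grid, at the two ends of the rise. This gives at most $CK^54^i$ shapes over $I=[-n/2,3n/2]$. Lemmas \ref{lem:narrow} and \ref{lem:chain} produce a road of slope $\theta_++2^{i/2}\eps/2$. This slope is at most $3$ by Lemma \ref{lem:directed}.

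We apply the same two lemmas to the second road, with its gates (b). They produce a road of slope $\theta_-+3\eps/K$. The new frame has
\[
n'=L^2n,\qquad w'\geqslant w,\qquad\Theta'\geqslant\Theta\Big(1+\frac{2^{i/2}}{4KL}\Big),\qquad\text{cost at most }(2^iL)^C\cc .
\]
When $C_2$ is large, $(\Theta'/\Theta)^M\geqslant(2^iL)^{C+3}$ for all $i\geqslant0$. So the new frame is cheap, and $\log n-M\log\Theta$ has decreased by at least $1$.

\emph{Case 2: each road is regular and has no rise with probability at least $1/2$.} On this event, a dyadic decomposition gives
\begin{equation}\label{eq:norise}
h(t')-h(t)\leqslant C\eps\lambda\qquad\text{for }0\leqslant t\leqslant t'\leqslant\min(n,t+5\lambda).
\end{equation}
The increments $d_j=h(j\lambda)-h((j-1)\lambda)$, for $1\leqslant j\leqslant K$, are at most $\eps\lambda$. By (b), their sum is at least $-2\eps\lambda$. Hence their negative parts add up to at most $2w/K$, and at most $200$ of them are below $-w/(100K)$.

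Let $I_j=[(j-3)\lambda,(j+2)\lambda]$. By \eqref{eq:norise}, for all but $C$ indices $j$, the height of $\bar\pi$ oscillates by at most $w/(10K)$ over $I_j$. For all but $C\sqrt K$ indices, the crossing of $I_j^+$ by $\bar\pi$ costs at most $\cc/\sqrt K$. At least $K^{3/4}/4$ indices have both properties and also satisfy $d_j\geqslant-K^{-1/4}\eps\lambda$. Otherwise we would have $\sum_jd_j<-2\eps\lambda$. So some fixed $j$ has all three properties with probability at least $q=K^{-1/4}/8$.

Round $h((j-1)\lambda)$ and $h(j\lambda)$ to a grid of mesh $w/(10K^3)$. To each outcome we associate the band of half-width $w/(2K)$ over $I_j$ whose axis passes through the two rounded points. We give it gates of half-width $w/(2K^3)$ at these points. There are at most $CK^6$ such shapes, and their slopes lie in $[\theta_+-2K^{-1/4}\eps,\theta_++2\eps]$.

If $C_1$ is large, Lemma \ref{lem:narrow} gives a path in one of these shapes with mean cost at most $C\cc/\sqrt K$. We do the same for the other road. After translation and trimming, we obtain a frame with
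\[
n'=\lambda,\qquad0.9\,\frac wK\leqslant w'\leqslant1.1\,\frac wK,\qquad(\Theta'/\Theta)^M\geqslant1-CC_2K^{-1/4}\log L\geqslant\frac12 .
\]
Here $w'\geqslant K^{10}$ by Lemma \ref{lem:floor}. Since $CK^{-1/2}\leqslant(2K)^{-1/100}/2$, the new frame is cheap. Again $\log n-M\log\Theta$ has decreased by at least $1$. \qed

\begin{corollary}\label{cor:two}
There is $\alpha\in(0,1/100)$ such that the following holds for large $\ell$ and every supporting $\xi$. If $|z_1|,|z_2|\leqslant3\ell$ and $|z_1\wedge z_2|\geqslant\ell^{2-\alpha}$, then $\bar T(z_i)-\xi\cdot z_i>\ell^\alpha$ for $i=1$ or $i=2$.
\end{corollary}

\begin{proof}
Suppose not. We have $|z_i|\geqslant\ell^{1-\alpha}/3$. By \eqref{eq:cone}, the slopes of the $z_i$ lie in $[-2,2]$, and they differ by $\Theta\geqslant\ell^{-\alpha}/9$. For each $i$, concatenate taut paths from $kz_i$ to $(k+1)z_i$, each in its square $\square$. This gives a frame with $w=L\ell$ and cost $O(\ell^{3\alpha})$. For $\alpha=1/(200M+800)$ and large $\ell$, the frame is cheap.
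\end{proof}

\subsection{Proof of Theorem \ref{thm:dev}}\label{sec:dev}

Let $\rho=|z|$, $\ell=\rho^{1/5}$, $b=\ell^{\alpha/4}$ and $\Lambda=C\log\rho$. Suppose that
\begin{equation}\label{eq:rigid}
\P\big(T(0,z)\leqslant\bar T(z)-b\big)<\rho^{-C_3},
\end{equation}
with $C_3$ large. We call an event \emph{likely} if it has probability at least $\rho^{-C}$, for a constant $C$ that does not depend on $C_3$. Let $\pi$ be a taut path from $0$ to $z$ in $\square$. The event $\mathcal A=\{T(0,z)\leqslant\bar T(z)+1\}$ is likely, by Markov's inequality.

Suppose that it is likely that $\mathcal A$ holds and that $\pi$ visits two given points $x,y$ in this order. We claim that
\begin{equation}\label{eq:hered}
\P\big(T(x,y)\leqslant\bar T(y-x)-Cb\big)\leqslant\rho^{2-C_3}.
\end{equation}
Indeed, the variable $V=T(0,x)+T(x,y)+T(y,z)$ is at least $T(0,z)$, and it is likely that $V\leqslant\bar T(z)+C\Lambda$. Lemma \ref{lem:amp} and \eqref{eq:rigid} give $\E V\leqslant\bar T(z)+Cb$. With probability at least $\rho^{-2}$, the sum $T(0,x)+T(y,z)$ is at most its mean plus one. The FKG inequality and \eqref{eq:rigid} then give \eqref{eq:hered}.

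Take $\xi$ supporting at $z$. Cut $\pi$ at its successive exits from balls of radius $\ell$. There are at least $\rho^{4/5}/2$ full portions. On $\mathcal A$, by Lemma \ref{lem:alex} and tautness, one of them, from $x$ to $y$, satisfies
\[
T(x,y)\leqslant\xi\cdot(y-x)+2\Lambda .
\]
For some deterministic $x,y$ this is likely. Let $U$ be the rectangle of length $4\ell$ and width $4\ell^{1-\alpha}$, centered at $x$ and parallel to $y-x$. One of the two following events is also likely.

\emph{The portion leaves $U$.} We can then fix a point $m\notin U$ on it. By tautness, it is likely that $T(x,m)+T(m,y)\leqslant\xi\cdot(y-x)+C\Lambda$. Apply \eqref{eq:hered} to both pairs. We get $\bar T(m-x)+\bar T(y-m)\leqslant\xi\cdot(y-x)+Cb$. Since $\bar T(v)\geqslant\xi\cdot v$ for all $v$, this contradicts Corollary \ref{cor:two}.

\emph{The portion stays in $U$.} Then it is likely that $T_U(x,y)\leqslant\bar T(y-x)+C\Lambda$. By Lemma \ref{lem:shift}, it is likely that $T(x,y)\leqslant\bar T(y-x)-c\,\ell^{\alpha/2}$. This contradicts \eqref{eq:hered}.

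So \eqref{eq:rigid} is false for large $\rho$, and the theorem holds with $c_0=\alpha/20$. \qed

\medskip
We will use it in the following form.

\begin{lemma}\label{lem:ball}
Let $Q$ be a square of side at most $CR$ that contains the ball of center $x$ and radius $r$, where $R^c\leqslant r\leqslant R$. Let $a,a'\in Q$ lie outside this ball, and put $Z=T_Q(a,x)+T_Q(x,a')$. Condition on any set of couplings outside the ball. For large $R$, if $\P(Z\leqslant s)\geqslant R^{-20}$, then $\P(Z\leqslant s-r^{c_0/2})\geqslant R^{-C}$.
\end{lemma}

\begin{proof}
Cut a taut path from $a$ to $x$ at a point $y$ at distance about $r/20$ from $x$. Put $A=T_\square(x,y)$, which depends only on the ball, and $A'=T_Q(a,y)+T_Q(x,a')$. We always have $Z\leqslant A+A'$. For some deterministic $y$ and $s'$, both events $\{A\leqslant s'\}$ and $\{A'\leqslant s-s'+C\log R\}$ have probability at least $R^{-C}$.

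We claim that $\P(A\leqslant s'-2r^{c_0/2})\geqslant R^{-C'}$ for a large constant $C'$. If not, Lemma \ref{lem:amp} gives $\E A\leqslant s'+Cr^{c_0/2}$, and then Theorem \ref{thm:dev} gives the claim after all. The FKG inequality concludes the proof.
\end{proof}

\subsection{The erosion of a droplet}\label{sec:erosion}

\subsubsection{Free energy of a frozen set}

For $S\subset\Lambda_N$, let $\mu^S$ be the measure $\mu_N^{J,+}$ conditioned on the spins of $S$ being minus. For a set $A$ of sites, let $\delta A$ be the set of dual edges around it. Define
\[
W_S(\eta_0)=\frac{\sum_{A\subset\Lambda_N\setminus S}t^{\eta_0\triangle\delta A}}{\sum_{A\subset\Lambda_N\setminus S}t^{\delta A}},\qquad\F(S)=-\log W_S(\delta\Lambda_N).
\]
Consider the Fortuin--Kasteleyn measure with $S\cup\Lambda_N^c$ wired into one vertex. Then $W_S(\eta_0)$ is the probability that no open cycle crosses $\eta_0$ an odd number of times. This event is decreasing. Hence $W_S$ increases when $S$ shrinks, it decreases when edges are forced to be open, and
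\[
W_S(\eta_0\triangle\eta_1)\geqslant W_S(\eta_0)W_S(\eta_1).
\]
In particular $\F$ increases with $S$, and $0\leqslant\F\leqslant4\beta N$. Both $\mu^S$ and $\F(S)$ depend only on the set $D_S$ of edges that meet $\Lambda_N$ and do not have both ends in $S$.

We call \emph{islet} a connected component of $S$ of diameter at most $\log^2N$. For a square $Q\subset\Lambda_N$, the free energy $T_Q$ refers to the edges with both ends in $Q$.

\begin{lemma}\label{lem:surgery}
Assume that $S$ has no islet. Let $U_1,\dots,U_k\subset Q$. Let $(x_i,y_i)$ and $(p_j,q_j)$ be two families of pairs with the same endpoints modulo $2$. The $\mu^S$-probability that the contours contain edge-disjoint arcs in $U_i$ from $x_i$ to $y_i$, for $1\leqslant i\leqslant k$, is at most
\[
C^k\exp\Big(\F(S)-\F(S\setminus Q)-\sum_iT_{U_i\cap D_S}(x_i,y_i)+\sum_jT_Q(p_j,q_j)\Big).
\]
\end{lemma}

\begin{proof}
The sum $Z(D_S)$ allows whole components of $S$ to flip. By a Peierls estimate, it is at most twice the denominator of $W_S$.

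Fix arcs with union $\gamma$, and let $\Delta$ be the set of edges they reveal. By the monotonicity of $W$, the rest of the configuration weighs at most $Z(D_S\setminus\Delta)\,W_{S\setminus Q}(\delta\Lambda_N\triangle\gamma)$. The last factor depends only on the endpoints of the arcs, because $Q$ is simply connected and no longer frozen. Call it $W$. Summing with \eqref{eq:arcs}, we bound the probability by $C^ke^{\F(S)}W\prod_iG_{U_i\cap D_S}(x_i,y_i)$. Finally, the product inequality gives $e^{-\F(S\setminus Q)}\geqslant W\prod_jG_Q(p_j,q_j)$.
\end{proof}

\subsubsection{The erosion process}

Given $N$, we define $B$ and the intermediate scales by
\[
r_1=B^{4/c_0},\quad r_2=r_1^2,\quad r_3=r_2^{4/c_0},\quad R=r_3^4,\quad p_0=R^{-C_4},\quad N=R^{C_4+4},
\]
where $C_4$ is a large constant. A site $x\in S$ is \emph{exposed} if $\mu^{S\setminus\{x\}}(x\in\mathcal C)\geqslant e^{-B}$.

\begin{proposition}\label{prop:stuck}
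For large $N$ there is a random set $S\subset\Lambda_N$, with no exposed site, such that $\E|\Lambda_N\setminus S|\leqslant C\beta N^2/R$.
\end{proposition}

We start from $S=\Lambda_N$. At each stage, the \emph{revealed} couplings are those within distance $3$ of $S^c$. Let $Q(z)$ be the square of center $z$ and side $200R$. We say that $Q$ is \emph{calm} if $\F(S\setminus Q)>\F(S)-1$. We apply the first of the following rules that is available, and then delete all islets. Ties are broken in a fixed order.
\begin{enumerate}
\item If some $Q(z)\subset\Lambda_N$ fails to be calm with conditional probability at least $p_0$, given the revealed couplings, remove $Q(z)$ from $S$. We call this a \emph{sacrifice}.
\item Remove an exposed site.
\end{enumerate}
We stop when neither rule applies. All decisions depend only on revealed couplings. So the other couplings remain independent, with their original law.

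Each sacrifice lowers $\F$ by at least $1$ with conditional probability at least $p_0$. Hence the mean number of sacrifices is at most $4\beta N/p_0$. The mean number of sites within distance $400R$ of a sacrifice or of $\Lambda_N^c$ is therefore at most $C\beta N^2/R$. Proposition \ref{prop:stuck} follows from the next lemma.

\begin{lemma}
Let $z$ be at distance more than $400R$ from $\Lambda_N^c$. The probability that $z$ is removed, and that no sacrifice occurs within distance $400R$ of $z$, is at most $1/R$.
\end{lemma}

\begin{proof}
Put $Q=Q(z)$, and stop the analysis if a sacrifice occurs nearby. Every removed site $y\in Q$ was exposed, or belonged to an islet next to an exposed site. By monotonicity and finite energy, at all later stages,
\begin{equation}\label{eq:reach}
\mu^S(y\in\mathcal C)\geqslant e^{-2B}.
\end{equation}

Let $\rho_j=2R-jr_1$ for $0\leqslant j\leqslant R/r_1$. Let $S_j$ be the first state at which rule 1 is not available and the disk of center $z$ and radius $\rho_j$ is no longer contained in $S$. The set $S_j$ still contains the disk of radius $\rho_j-3$. At that stage, $Q$ is calm with conditional probability at least $1-p_0$. If $z$ is removed, all these stages are reached.

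We fix a small absolute constant $\zeta>0$.

\emph{Step 1: the old boundary.} Let $S=S_{j-1}$, and let $x$ be a dual vertex within distance $2r_1$ of the circle of radius $\rho_{j-1}$. Consider the dual edges within distance $2\zeta R$ of $x$ that separate the component of $z$ in $S$ from a removed site. Let $\Gamma$ be the set of their endpoints. When such a removed site is in $\mathcal C$, the line through the edge surrounds the disk. We claim:
\begin{enumerate}[(A)]
\item any $k\leqslant CR/r_3$ points of $\Gamma$ lie on a single arc in the ball of center $x$ and radius $R'=\sqrt\zeta R$, with $\mu^S$-probability at least $e^{-2kB}/2$;
\item $\Gamma$ is covered by $CR/r_3$ balls of radius $r_3$.
\end{enumerate}
Both statements depend only on revealed couplings. Since $Q$ is calm with positive conditional probability, we may assume that it is calm while proving them.

Suppose that two different arcs of the ball come within distance $2\zeta R+1$ of $x$, with their four ends on the circle of radius $R'$. These ends avoid the disk. Seen from $x$, they lie in a sector of angle $\pi+O(\sqrt\zeta)$. So two of them are at distance at most $1.1R'$ from each other. In Lemma \ref{lem:surgery}, replace the two corresponding half-arcs by a path between these ends and a path of length $O(\zeta R)$ near $x$. By Lemma \ref{lem:basic}, the gain is at least
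\[
\beta R'\big(1.7-1.1\sqrt2-O(\sqrt\zeta)\big)\geqslant\beta R'/10 .
\]
So this event has probability at most $R^Ce^{-\beta R'/10}$, which is much less than $e^{-2kB}$. With \eqref{eq:reach} and the FKG inequality, this proves (A).

If the $k$ points are $r_3$-separated, Lemma \ref{lem:surgery} bounds the probability in (A) by $k!\,C^k\exp(-c\beta kr_3+C\beta R)$. Comparing the two bounds shows that $k\leqslant CR/r_3$, which is (B).

\emph{Step 2: improbable events.} For $a,a'\in\Gamma$, put $s_0=T_{Q\cap D_S}(a,a')$. This is a function of the revealed couplings, and $T_Q(a,a')\leqslant s_0$. By (A) and Lemma \ref{lem:surgery}, we have $T_Q(a,a')>s_0-5B$ whenever $Q$ is calm. Thus, given the revealed couplings,
\begin{equation}\label{eq:calm}
\P\big(T_Q(a,a')\leqslant s_0-5B\big)\leqslant p_0 .
\end{equation}
Let $U$ be the set of unrevealed edges within distance $2r_3$ of $\Gamma$. By (B), $|U|\leqslant CRr_3$. Consider the following events, for $b,b'$ within distance $\zeta R$ of $x$.
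\begin{enumerate}[(E1)]
\item $T_Q(a,b)+T_Q(b,a')\leqslant s_0+B^{3/2}$, where the ball of radius $r_1/2$ around $b$ is unrevealed.
\item $T_Q(a,b)+T_Q(b,a')\leqslant s_0+r_2^{3/2}$, where the ball of radius $r_3/2$ around $b$ is unrevealed.
\item $T_Q(a,b)+T_U(b,b')+T_Q(b',a')\leqslant s_0+r_2^{3/2}$, where $|b-b'|\geqslant\zeta R/20$.
\end{enumerate}
Each left side is at least $T_Q(a,a')$. Suppose that one of these events has conditional probability at least $R^{-20}$. We apply Lemma \ref{lem:ball} for (E1) and (E2), and Lemma \ref{lem:shift} for (E3). They lower the threshold by $cB^2$, $cr_2^2$ and $cr_3^{3/2}$ respectively, with probability at least $R^{-C}$. This contradicts \eqref{eq:calm} if $C_4$ is large.

There are at most $CR^{11}$ choices of $(j,x,a,a',b,b')$. So, outside an event of probability at most $1/R$, none of these events occurs and $Q$ is calm at every $S_j$. We now show that $z$ cannot then be removed.

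\emph{Step 3: the new interface.} Suppose that all the stages are reached. Let $x_j$ be an endpoint of a dual edge that separates the removed site of $\Lambda_N\setminus S_j$ closest to $z$ from a neighbor closer to $z$. By \eqref{eq:reach}, with $\mu^{S_j}$-probability at least $e^{-2B}$, a line through this edge surrounds the disk.

Fix a square grid of mesh $\zeta R/10$. Follow the line in both directions from $x_j$, until it reaches the boundary of the $3\times3$ block of grid squares around $x_j$. Call the resulting arc $\gamma_j$. Since $Q$ is calm, Lemma \ref{lem:surgery} allows us to choose $\gamma_j$ such that any points $y,b,b',y'$, in this order on it, satisfy
\begin{equation}\label{eq:geod}
T_Q(y,b)+T_V(b,b')+T_Q(b',y')\leqslant T_Q(y,y')+3B .
\end{equation}
Here $V=Q$, or $V=U$ if the arc from $b$ to $b'$ lies in the set $U$ of Step 2 for $x=x_j$. Indeed the violations of \eqref{eq:geod} have probability at most $R^Ce^{-3B}$.

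The ends of $\gamma_j$ lie on the grid, within distance $1$ of $S_j^c$. Consider the indices $j$ for which one of these ends is farther than $r_2$ from $S_{j-1}^c$. Those ends are $(r_2-1)$-separated from each other. The grid has length at most $CR$ near the disk, so there are at most $CR/r_2$ such indices. This is less than $R/r_1$. Hence we can fix $j\geqslant1$ such that both ends of $\gamma_j$ are within distance $r_2$ of $S^c_{j-1}$.

We use Steps 1 and 2 with $x=x_j$. The ball of radius $r_1/2$ around $x_j$ is unrevealed at the stage $S_{j-1}$. Follow $\gamma_j$ from $x_j$ in both directions, until it comes within distance $10$ of $S_{j-1}^c$ or ends. Let $y,y'$ be the stopping points, and $a,a'$ the nearest points of $\Gamma$. Recall that $T_Q(a,a')\leqslant s_0$.

If both $y$ and $y'$ are within distance $10$ of $S_{j-1}^c$, then \eqref{eq:geod} gives (E1) with $b=x_j$. Otherwise, one of the two half-arcs has its endpoints at distance at least $\zeta R/20$, and it uses only unrevealed edges. Moreover $|y-a|$ and $|y'-a'|$ are at most $r_2+2$. If this half-arc has a point at distance at least $r_3$ from $S_{j-1}^c$, then \eqref{eq:geod} gives (E2). If not, it lies in $U$, and \eqref{eq:geod} gives (E3). Each case is a contradiction.
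\end{proof}

\subsection{The bottleneck}\label{sec:bottleneck}

Let $S$ be a nonempty set with no exposed site. We consider the decreasing event and the conditioned measure
\[
\Omega=\{\mathcal C\cap S=\emptyset\},\qquad\nu=\mu_N^{J,+}(\,\cdot\mid\Omega).
\]
Let $\partial\Omega$ be the set of configurations of $\Omega$ that can leave it in one flip.

\begin{lemma}\label{lem:bottle}
For large $N$, we have $\mu_N^{J,+}(\Omega)\leqslant1/2$ and $\nu(\partial\Omega)\leqslant e^{-cB}$.
\end{lemma}

\begin{proof}
The first bound is the Peierls estimate at one site of $S$. For the second, condition $\nu$ on the plus clusters that meet $S$. Outside these clusters we see an Ising measure with minus spins frozen on $S$ and on their boundary. So the law of $\mathcal C$ under $\nu$ is dominated by its law under $\mu^S$.

Let $y$ be within distance $d$ of $S$, and let $x$ be a nearest site of $S$. By the FKG inequality and finite energy,
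\[
\mu^S(y\in\mathcal C)\leqslant e^{C\beta d}\mu^{S\setminus\{x\}}(x\in\mathcal C)\leqslant e^{C\beta d-B}.
\]
Take $d=B/(2C\beta)$. Then $\mathcal C$ comes within distance $d$ of $S$ with $\nu$-probability at most $CN^2e^{-B/2}$.

If it does not, leaving $\Omega$ in one flip requires a plus cluster, distinct from $\mathcal C$, of diameter at least $d-2$. Given $\mathcal C$, the other spins have minus boundary condition. So such a cluster has probability at most $N^2e^{-c\beta d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S$ be given by Proposition \ref{prop:stuck}. Both $B$ and $R$ are positive powers of $N$. By Markov's inequality, $|\Lambda_N\setminus S|\leqslant N^{2-c}$ with probability at least $1-N^{-c}$.

By Lemma \ref{lem:bottle}, the test function $\mathbf 1_\Omega$ shows that the spectral gap is at most $O(N^2e^{-cB})$. The mixing time is at least a constant times the relaxation time. This gives (i).

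The dynamics restricted to $\Omega$ is stationary under $\nu$. So, started from $\nu$, the true dynamics leaves $\Omega$ before time $t$ with probability $O(tN^2e^{-cB})$. By attractivity, the same bound holds from the minus configuration. On $\Omega$ we have $\mathcal C\cap\Lambda_N\subset\Lambda_N\setminus S$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:auto}]
Take $N=\lceil(\log t)^{C}\rceil$, with $C$ so large that $t\leqslant\exp(N^c)$. By Proposition \ref{prop:stuck}, we can translate the box so that $0\in S$ with probability at least $1-N^{-c}$. In that case $\nu(\sigma_0)\leqslant-1/2$, by the Peierls estimate given $\mathcal C$.

Let $\sigma$ be any configuration equal to $-1$ in the box. By attractivity, the infinite volume dynamics started from $\sigma$ lies below the dynamics in the box started from $\nu$. Hence $P_t^J\sigma_0(\sigma)\leqslant-1/4$. Such configurations have $\mu^{J,+}$-probability at least $e^{-C\beta N^2}$, while $\mu^{J,+}(\sigma_0)\geqslant0$. The variance is therefore at least $e^{-C\beta N^2}/16$.
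\end{proof}

\end{document}
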